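\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{defi}{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rmF}{\mathrm{F}}
\newcommand{\y}{\boldsymbol{y}}
\newcommand{\w}{\boldsymbol{w}}
\newcommand{\e}{\boldsymbol{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ntr}{\overline{\operatorname{tr}}}
\newcommand{\re}{\operatorname{Re}}

\title{Explicit Measurement Operators for Stable\\ Low-Rank Matrix Reconstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
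\maketitle

\begin{abstract}
Stable reconstruction of low-rank matrices from a nearly minimal number of measurements is shown to require no randomness. For all $r\le n_1\le n_2$, a deterministic polynomial-time algorithm produces $rn_2\,\mathrm{polylog}(n_2)$ linear measurements from which nuclear norm minimization recovers every $n_1\times n_2$ matrix of rank $r$. The recovery is stable under noise and under deviation from low rank, and no incoherence or positivity is assumed. The number of measurements and the $\ell_*$-constrained minimal singular value ($\ell_*$-CMSV) of the operator are both optimal up to polylogarithmic factors. For exact recovery, and for error bounds in the Schatten $p$-norms with $p<2$, the overhead is only polylogarithmic in $n_2/r$. The construction also gives explicit sections of the nuclear ball with nearly minimal diameter. It rests on a family of polylogarithmically many unitary matrices that flattens every subspace of a given dimension.
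\end{abstract}

\section{Introduction}\label{sec:intro}

Low-rank models are used throughout signal processing, system identification, and quantum state tomography. The basic inverse problem is to reconstruct a matrix $X\in\R^{n_1\times n_2}$, $n_1\le n_2$, of rank about $r$ from
\begin{equation}\label{model}
\y=\A(X)+\w,
\end{equation}
where $\A:\R^{n_1\times n_2}\to\R^m$ is linear and $\w$ is noise. If $\A$ is drawn from a subgaussian ensemble, then with high probability nuclear norm minimization solves this problem stably once $m$ is of order $rn_2$ \cite{RFP,CP,KKRT}. Random Pauli measurements do so with a polylogarithmic overhead \cite{Liu}.

These results describe ensembles, whereas a measurement device implements one operator. Tang and Nehorai \cite{TN} asked how the quality of that operator can be known before it is used. They showed that the errors of three convex programs are controlled by a single number, the $\ell_*$-CMSV, and they left its efficient computation open. To our knowledge, no efficient method is known that certifies a random operator with a nearly minimal number of measurements. The alternative is to construct an operator whose quality is guaranteed by a proof.

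This paper gives such a construction for all dimensions and all ranks. The operator has $m\le rn_2\,\mathrm{polylog}(n_2)$ measurements and is computed in deterministic polynomial time. Under the normalization used for isotropic random operators, its $\ell_*$-CMSV of order $r$ is at least $1/\mathrm{polylog}(n_2)$. A variant with $rn_2\,\mathrm{polylog}(n_2/r)$ measurements gives exact recovery, as well as stability in the Schatten $p$-norm for a fixed $p<2$. Thus any fixed fraction of $n^2$ explicit measurements suffices to recover all $n\times n$ matrices whose rank is a small enough fraction of $n$.

Earlier deterministic designs have more limited guarantees. Forbes and Shpilka \cite{FS} recover $n\times n$ matrices of rank at most $r$ from $4nr$ noiseless measurements with an algebraic decoder, and they leave stability under noise open. Kech \cite{Kech} gives explicit measurements for the convex recovery of positive semidefinite matrices. Sampling along expander graphs \cite{BJ,BV} requires incoherent matrices and a number of samples that is superlinear in $r$. For vectors, explicit almost Euclidean subspaces of $\ell_1$ were constructed in \cite{Indyk,GLR,FHS}, and recent progress on explicit restricted isometries appears in \cite{KM}. These vector constructions do not address the arbitrary row and column spaces of a low-rank matrix. We know of no earlier explicit operator with $rn^{1+o(1)}$ measurements, for general $r$, from which nuclear norm minimization provably recovers all matrices of rank $r$, even without noise.

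Our measurements are partial traces of unitarily rotated copies of $X$. Harrow, Montanaro, and Short \cite{HMS} showed that a \emph{random} rotation followed by a partial trace compresses quantum states of rank $r$ to dimension $O(\sqrt{nr})$. The main task here is to replace the random rotation by a short explicit list. This is a form of the short-seed decoupling problem studied in \cite{BFW,BFSS}.

Several ideas are borrowed from the theory of randomness extractors. We split a source at a guessed position and use one part to seed the other, following \cite{NZ,TaShma}. We move entropy by an expander that is controlled by part of the source, as in the zig-zag product \cite{RVW}. Our decoupling step adapts Trevisan's extractor \cite{Trevisan,RRV} and its analysis in the presence of quantum side information \cite{KT,DPVR}. Small-bias sets of Pauli matrices were used in \cite{AS}. All the matrix statements that we need from this circle of ideas are proved below, except for the quantum expander of \cite{GE}.

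Section \ref{sec:model} fixes the notation and recalls the algorithms and two pseudorandom objects. Section \ref{sec:bounds} states the main theorem and derives the error bounds. Section \ref{sec:operator} builds the measurement operator from flattening families of unitaries, and Section \ref{sec:flat} constructs these families. Section \ref{sec:concl} contains concluding remarks. Three supporting proofs are given in the appendices.

\section{Notation, Measurement Model, Reconstruction Algorithms, and Pseudorandom Tools}\label{sec:model}

\subsection{Notation}
The singular values of a matrix $X$ are $\sigma_1(X)\ge\sigma_2(X)\ge\cdots$, and $\|X\|_{S_p}$ is their $\ell_p$ norm. The cases $p=1,2,\infty$ are written $\|X\|_*$, $\|X\|_\rmF$, and $\|X\|$. We put $K_s(X)=\sum_{i\le s}\sigma_i(X)$ and $\langle X,Y\rangle=\tr(X^*Y)$. An \emph{isometry} is a matrix with orthonormal columns. Logarithms are to base $2$. The letter $C$ denotes absolute constants and $C_p$ denotes constants that depend only on $p$; their values may change from line to line.

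Let $\cH_t=(\CC^3)^{\otimes t}$, with standard basis $\{\e_x:x\in\FF_3^t\}$. For an operator $X$ on $\cH_c\otimes\CC^N$, let $\tr_cX$ be the sum of its $3^c$ diagonal blocks, that is, its partial trace over the first $c$ factors. Put
\[
\cE_c(X)=3^{-c}I\otimes\tr_cX .
\]

Let $\omega=e^{2\pi i/3}$. For $u=(a,b)\in\FF_3^c\times\FF_3^c$, the Weyl matrix $W_u$ is defined by $W_u\e_x=\omega^{b\cdot x}\e_{x+a}$. We also write $W_u$ for $W_u\otimes I$. These unitary matrices form an orthogonal basis of the operators on $\cH_c$. The product $W_uW_v$ is a scalar multiple of $W_{u+v}$, and
\[
W_u^3=I,\qquad W_vW_uW_v^*=\omega^{[v,u]}W_u,
\]
where $[\cdot,\cdot]$ is a nondegenerate alternating form on $\FF_3^{2c}$. Orthogonal complements in $\FF_3^{2c}$ are taken with respect to this form.

Every operator on $\cH_c\otimes\CC^N$ has a unique expansion $\sum_uW_u\otimes X_u$. Let $\cP_\Omega$ be the orthogonal projection that keeps the terms with $u\in\Omega$. For a subspace $T\subset\FF_3^{2c}$, orthogonality of characters gives
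\begin{equation}\label{twirl}
\cP_{u+T}(X)=\E_{v\in T^\perp}\,\omega^{-[v,u]}\,W_vXW_v^* .
\end{equation}
In particular, $\cP_{u+T}$ is a contraction in the nuclear and operator norms, and $\cP_{\{0\}}=\cE_c$. All expectations in this paper are finite averages.

\subsection{The Measurement Model}
Write $\A(X)=(\langle A^k,X\rangle)_{k\le m}$ in \eqref{model}. Statements about noise require a choice of scale.

\begin{defi}
The \emph{energy} of $\A$ is $\sum_k\|A^k\|_\rmF^2$. The operator is \emph{normalized} if its energy is at most $n_1n_2$.
\end{defi}

If $\sqrt m\A$ is an isotropic random operator, as in \cite{TN}, then $\A$ has expected energy exactly $n_1n_2$. We call an operator, or a list of matrices, \emph{explicit} if a deterministic algorithm computes all its entries in time polynomial in the matrix dimension and in the number of bits requested.

\subsection{Reconstruction Algorithms}
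The matrix Basis Pursuit (mBP) is
\begin{equation}\label{mbp}
\min_Z\|Z\|_*\quad\text{s.t.}\quad\|\y-\A(Z)\|_2\le\varepsilon .
\end{equation}
The matrix Dantzig selector (mDS) uses the constraint $\|\A^*(\y-\A(Z))\|\le\mu$ instead. The matrix LASSO (mLASSO) minimizes $\frac12\|\y-\A(Z)\|_2^2+\mu\|Z\|_*$. We denote a solution by $\hat X$.

\begin{defi}[\cite{TN}]
For $\tau\ge1$, the $\ell_*$-CMSV of $\A$ is
\[
\rho_\tau(\A)=\min\{\|\A(X)\|_2:\ \|X\|_\rmF=1,\ \|X\|_*^2\le\tau\}.
\]
\end{defi}

Suppose that $X$ has rank $r$. By \cite[Theorem 1]{TN}, the error $\|\hat X-X\|_\rmF$ is at most
\begin{equation}\label{tnbounds}
\frac{2\varepsilon}{\rho_{8r}(\A)},\qquad
\frac{4\sqrt{2r}\,\mu}{\rho_{8r}^2(\A)},\qquad
\frac{6\sqrt{2r}\,\mu}{\rho_{32r}^2(\A)}
\end{equation}
for the mBP, the mDS, and the mLASSO, provided that $\|\w\|_2\le\varepsilon$, $\|\A^*(\w)\|\le\mu$, and $\|\A^*(\w)\|\le\mu/2$, respectively.

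\subsection{Small-Bias Sets and Quantum Expanders}
A random vector $u\in\FF_3^{2c}$ is \emph{$\delta$-biased} if $|\E_u\omega^{[v,u]}|\le\delta$ for all $v\ne0$.

\begin{lm}[\cite{AGHP}]\label{lm:bias}
For $c\ge1$ and $\delta\in(0,1)$ there is a map $z:\FF_3^b\to\FF_3^{2c}$, with $3^b\le36c^2/\delta^2$, whose value at a uniformly distributed point is $\delta$-biased. It is computable in time polynomial in $c/\delta$.
\end{lm}

Indeed, take the smallest field of characteristic $3$ with at least $2c/\delta$ elements, and map a pair $(x,x')$ of its elements to the vector of field traces of $x^ix'$, $0\le i<2c$. The bias at $v\neq 0$ is the proportion of roots of a nonzero polynomial of degree less than $2c$.

\begin{lm}[\cite{GE}]\label{lm:expander}
For odd $N$ and $k\ge1$ there are unitaries $O_a$ on $\CC^N$, indexed by $a\in\FF_3^{2k}$ and each computable in time polynomial in $N$ and $k$, such that
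\[
\Big\|\E_a\,O_a^*XO_a-\frac{\tr X}{N}I\Big\|_\rmF\le0.9^k\|X\|_\rmF\quad\text{for all }X .
\]
\end{lm}

The quantum Margulis expander of \cite{GE} consists of eight unitaries and contracts traceless matrices by the factor $5\sqrt2/8$. Adding the identity gives nine unitaries and the factor $(1+5\sqrt2)/9<0.9$. Lemma \ref{lm:expander} follows by taking all products of length $k$.

\section{Recovery Error Bounds}\label{sec:bounds}

\subsection{The Main Inequality}
Our main result is a robust null space inequality for an explicit operator. It is proved in Sections \ref{sec:operator} and \ref{sec:flat}.

\begin{thm}\label{thm:main}
Fix a rational $p\in(1,2]$ and put $q=1-1/p$. For all positive integers $n_1\le n_2$ and $r$, there is an explicit normalized operator $\A:\R^{n_1\times n_2}\to\R^m$ with $m\le\Lambda rn_2$ such that every $X\in\R^{n_1\times n_2}$ satisfies
\begin{equation}\label{main}
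\|X\|_{S_p}\le2r^{-q}\|X\|_*+\Lambda\,r^{1/2-q}\|\A(X)\|_2 .
\end{equation}
Here
\begin{equation}\label{Lambda}
\Lambda=\begin{cases}
C\log^C(2n_2),&p=2,\\
C_p\log^C(2+n_2/r),&p<2 .
\end{cases}
\end{equation}
\end{thm}

\subsection{$\ell_*$-CMSV and Error Bounds}

\begin{cor}\label{cor:cmsv}
For every $\tau\ge1$ there is an explicit normalized operator with
\[
m\le C\tau n_2\log^C(2n_2)\qquad\text{and}\qquad
\rho_\tau(\A)\ge\frac1{C\log^C(2n_2)} .
\]
\end{cor}

\begin{IEEEproof}
Take $p=2$ and $r=\lceil16\tau\rceil$ in Theorem \ref{thm:main}. If $\|X\|_\rmF=1$ and $\|X\|_*^2\le\tau$, then \eqref{main} gives $1\le\frac12+\Lambda\|\A(X)\|_2$.
\end{IEEEproof}

Both bounds are optimal up to the logarithmic factors. If $r\le n_1$ and $\rho_r(\A)>0$, then $\A$ is injective on the matrices supported on the first $r$ rows, so $m\ge rn_2$. Moreover, the average of $\|\A(X)\|_2^2$ over the $n_1n_2$ matrix units is at most $1$ for a normalized operator, so $\rho_\tau(\A)\le1$.

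Taking $\tau=32r$ and using \eqref{tnbounds}, we obtain one explicit operator for which the mBP has error at most $\varepsilon\,\mathrm{polylog}(n_2)$, while the mDS and the mLASSO have error at most $\sqrt r\mu\,\mathrm{polylog}(n_2)$. The next corollary also covers matrices that are not exactly of low rank.

\begin{cor}\label{cor:recovery}
Let $p$ and $q$ be as in Theorem \ref{thm:main}, and let $r\le n_1$. There is an explicit normalized operator with $m\le\Lambda rn_2$, where $\Lambda$ has the form \eqref{Lambda}, with the following property. For every $X$ and every $\w$ with $\|\w\|_2\le\varepsilon$, each solution of \eqref{mbp} satisfies
\[
\|\hat X-X\|_{S_p}\le r^{-q}\sum_{i>r}\sigma_i(X)+\Lambda\,r^{1/2-q}\varepsilon .
\]
In particular, $Crn_2\log^C(2+n_2/r)$ explicit measurements suffice for the exact recovery of all matrices of rank at most $r$ by nuclear norm minimization.
\end{cor}

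\begin{IEEEproof}
Let $H=\hat X-X$. Then $\|\A(H)\|_2\le2\varepsilon$. Mirsky's inequality and the minimality of $\hat X$ give
\[
\sum_i|\sigma_i(X)-\sigma_i(H)|\le\|X+H\|_*\le\|X\|_* .
\]
Splitting the sum at $i=r$, we find
\[
\|H\|_*\le2K_r(H)+2\sum_{i>r}\sigma_i(X)\le2r^q\|H\|_{S_p}+2\sum_{i>r}\sigma_i(X).
\]
Use Theorem \ref{thm:main} with $\lceil8^{1/q}\rceil r$ in place of $r$. The coefficient of $\|H\|_*$ in \eqref{main} is then at most $r^{-q}/4$, and the resulting term $\frac12\|H\|_{S_p}$ is absorbed on the left. For the last assertion take $p=3/2$.
\end{IEEEproof}

\subsection{Sections of the Nuclear Ball}
A random section of the unit nuclear ball of $\R^{n\times n}$ of codimension $m$ has Euclidean diameter $O(\sqrt{n/m})$ \cite{TN}. More generally, the Gelfand widths of this ball in $S_p$ have order $\min\{1,n/m\}^{q}$ \cite{CDK}. The null spaces of our operators nearly attain these widths.

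\begin{cor}\label{cor:sections}
For $1\le m\le n^2$ there is an explicit subspace of $\R^{n\times n}$ of codimension at most $m$ on which
\[
\|X\|_{S_p}\le\Lambda'(n/m)^q\|X\|_* .
\]
Here $\Lambda'=C\log^C(2n)$ if $p=2$, and $\Lambda'=C_p\log^C(2n^2/m)$ if $p<2$.
\end{cor}

\begin{IEEEproof}
Put $r=\lfloor m/(n\Lambda')\rfloor$. If $r=0$, the inequality holds on the whole space. Otherwise $r\ge m/(2n\Lambda')$, and $\Lambda\le\Lambda'$ once the leading constant in $\Lambda'$ is large enough. The null space of the operator in Theorem \ref{thm:main} then has codimension at most $m$. Finally, $2r^{-q}\le\Lambda'(n/m)^q$ when $\Lambda'\ge8$.
\end{IEEEproof}

For $p<2$ and $m$ proportional to $n^2$, no logarithmic loss remains. For example, there is an explicit subspace of dimension at least $0.99n^2$ on which $\|X\|_*$ and $n^{q}\|X\|_{S_p}$ agree up to a factor that depends only on $p$.

\section{Construction of the Measurement Operator}\label{sec:operator}
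We work with complex $n\times n$ matrices, $n=3^t$, until the last step of this section.

\subsection{Flattening Families}
Let $B$ be a matrix whose columns lie in $\cH_f\otimes\CC^N$. Cut it into row blocks $B_x$, $x\in\FF_3^f$, of $N$ rows each, and let $\cF_f(B)$ be the matrix obtained by placing these blocks side by side. Then $\cF_f$ preserves inner products, and
\begin{equation}\label{fold}
\cF_f(B)\cF_f(B')^*=\tr_f(BB'^*).
\end{equation}
Define a norm and its dual norm by
\[
\|B\|_{(f)}=3^{f/2}\|\cF_f(B)\|,\qquad \|B\|_{(f)}^\circ=3^{-f/2}\|\cF_f(B)\|_* .
\]
By \eqref{twirl} and \eqref{fold},
\begin{equation}\label{foldnorm}
\|B\|_{(f)}^2=9^f\|\cE_f(BB^*)\|=\Big\|\sum_{v\in\FF_3^{2f}}W_vBB^*W_v^*\Big\| .
\end{equation}
Keeping only the term $v=0$, and using $\cE_{f+1}=\cE_{f+1}\cE_f$, we obtain
\begin{equation}\label{foldcompare}
\|B\|\le\|B\|_{(f)},\qquad\|B\|_{(f+1)}\le3\|B\|_{(f)} .
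\end{equation}

The norm $\|\cdot\|_{(f)}$ plays the role of a coherence parameter. For an $n\times s$ isometry, it is small when the $9^f$ Weyl translates of the column space overlap little. Taking traces in \eqref{foldnorm} shows that $\|B\|_{(f)}^2\ge9^fs/n$, so $s=n9^{-f}$ is the largest dimension at which this can be expected. The following notion is a matrix version of a Kashin representation \cite{LV}.

\begin{defi}
Let $0\le f\le t/2$. A \emph{family} is a finite list of unitaries $U$ on $\cH_t$ together with a probability distribution on the list. It is \emph{$(f,L)$-flattening} if every $B\in\CC^{n\times s}$ with $s\le n9^{-f}$ can be written as
\[
B=\E_U\,U^*B_U,\qquad\text{where }\|B_U\|_{(f)}\le L\|B\|\text{ for all }U .
\]
\end{defi}

\begin{thm}\label{thm:flat}
For all integers $0\le f\le t/2$ there is an explicit $(f,L)$-flattening family of $D$ unitaries on $\cH_t$, with $1\le L,D\le(f+1)^C$.
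\end{thm}

These bounds do not depend on $t$. Theorem \ref{thm:flat} is proved in Section \ref{sec:flat}.

\subsection{Partial Trace Measurements}
We first control the sum of the $s$ largest singular values.

\begin{pro}\label{pro:scale}
Let $0\le f\le t/2$, $s=n9^{-f}$, and $a\in(0,1)$. There is a complex linear operator $\cB$ on $\CC^{n\times n}$, computable in time polynomial in $n/a$, that has energy $n^2$, has at most $\Theta a^{-2}ns$ measurements, and satisfies
\begin{equation}\label{scale}
K_s(X)\le a\|X\|_*+\Theta\sqrt s\,\|\cB(X)\|_2\quad\text{for all }X,
\end{equation}
where $\Theta=(f+2)^C$.
\end{pro}

\begin{IEEEproof}
If $f=0$, measure all entries. Otherwise let $U$ and $U'$ be independent members of the family in Theorem \ref{thm:flat}. Let $u\in\FF_3^{2f}$ be an independent $\delta$-biased vector from Lemma \ref{lm:bias}, with $\delta=a/L^2$. For every outcome $(U,U',u)$, of probability $\pi$, the operator $\cB$ records all entries of
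\begin{equation}\label{measurement}
\sqrt{3^f\pi}\;\tr_f\big(W_u^*\,UXU'^*\big).
\end{equation}
There are at most $36f^2D^2/\delta^2$ outcomes, and each contributes $n^29^{-f}=ns$ measurements. Each entry of the partial trace is the inner product of $X$ with a matrix of squared Frobenius norm $3^f$. Hence the energy is $n^2$.

Consider the map
\[
\Psi(Y)=3^f\,\E_u\,W_u\otimes\tr_f(W_u^*Y)=9^f\,\E_u\cP_{\{u\}}(Y)=\sum_{v\in\FF_3^{2f}}\chi(v)W_vYW_v^*,
\]
where $\chi(v)=\E_u\omega^{-[v,u]}$ by \eqref{twirl}. We have $\chi(0)=1$ and $|\chi(v)|\le\delta$ for $v\ne0$. For matrices $Z,Z'\in\CC^{n\times s}$, the difference $\Psi(ZZ'^*)-ZZ'^*$ is the product of the block row $[W_vZ]_{v\ne0}$, a diagonal matrix of norm at most $\delta$, and the adjoint of $[W_vZ']_{v\ne0}$. By \eqref{foldnorm},
\begin{equation}\label{mixing}
\|\Psi(ZZ'^*)-ZZ'^*\|\le\delta\|Z\|_{(f)}\|Z'\|_{(f)} .
\end{equation}

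Given $X$, let the isometries $B$ and $B'$ consist of its first $s$ left and right singular vectors. Write $B=\E\,U^*B_U$ and $B'=\E\,U'^*B'_{U'}$ by the flattening property, and put $Y=B_U(B'_{U'})^*$. Then
\[
K_s(X)=\langle BB'^*,X\rangle=\E_{U,U'}\langle Y,UXU'^*\rangle .
\]
By \eqref{mixing}, replacing $Y$ by $\Psi(Y)$ changes the right side by at most $\delta L^2\|X\|_*=a\|X\|_*$. After this replacement it equals
\begin{equation}\label{certificate}
3^f\,\E_{U,U',u}\big\langle\tr_f(W_u^*Y),\ \tr_f(W_u^*UXU'^*)\big\rangle .
\end{equation}
By \eqref{fold} and \eqref{foldcompare},
\[
3^{f/2}\|\tr_f(W_u^*Y)\|_\rmF\le\|B_U\|_\rmF\|B'_{U'}\|_{(f)}\le L^2\sqrt s .
\]
The Cauchy--Schwarz inequality now bounds the modulus of \eqref{certificate} by $L^2\sqrt s\|\cB(X)\|_2$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
If $r\ge n_1$, measure all entries. Otherwise let $n$ and $s_0$ be the smallest powers of $9$ with $n\ge n_2$ and $s_0\ge r$, and write $s_0=n9^{-f_0}$. For $0\le j\le\log_9s_0$, put
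\[
s_j=s_09^{-j},\qquad a_j=\frac{9^{-jq}}{18(j+1)^2}.
\]
Let $\cB_j$ be the operator of Proposition \ref{pro:scale} for $s_j$ and $a_j$, and let $\Theta_j=(f_0+j+2)^C$ be its constant. Stack the operators $\cB_j/(j+1)$ into one operator $\cB$. Its energy is at most $2n^2$.

For $s_j\le i<9s_j$ we have $\sigma_i(X)\le K_{s_j}(X)/s_j$. For $i\ge9s_0$ we have $\sigma_i(X)\le\|X\|_*/s_0$, so these remaining singular values have $\ell_p$ norm at most $s_0^{-q}\|X\|_*$. Using \eqref{scale}, we obtain
\begin{align*}
\|X\|_{S_p}&\le s_0^{-q}\|X\|_*+9\sum_js_j^{-q}K_{s_j}(X)\\
&\le2s_0^{-q}\|X\|_*+9s_0^{1/2-q}\Big(\sum_j(j+1)\Theta_j9^{-j(1/2-q)}\Big)\|\cB(X)\|_2 .
\end{align*}
The number of measurements is at most
\[
324\,ns_0\sum_j(j+1)^4\Theta_j9^{-j(1-2q)} .
\]
If $p<2$, then $q<1/2$ and both sums are at most $C_p(f_0+2)^C$. If $p=2$, both are at most $C\log^C(2n)$. Since $r\le s_0<9r$ and $n<9n_2$, these are the bounds claimed in the theorem.

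It remains to pass to real rectangular matrices. An $n\times n$ array contains $\lfloor n/n_1\rfloor\ge n/(2n_1)$ disjoint blocks of size $n_1\times n_2$. The restriction of $\cB$ to one of them has energy at most $4nn_1\le36n_1n_2$. Approximating these energies, we can select a block with energy at most $49n_1n_2$. Restrict $\cB$ to real matrices supported on that block, separate real and imaginary parts, and divide by $7$. The resulting operator $\A$ is normalized, has twice as many measurements as $\cB$, and satisfies $\|\A(X)\|_2=\|\cB(X)\|_2/7$.
\end{IEEEproof}

\section{Construction of Flattening Families}\label{sec:flat}

The construction is recursive. Proposition \ref{pro:decouple} below flattens a matrix by means of a seed of polylogarithmically many symbols. Listing all seeds would give a family of more than polynomial size in $f$. We therefore cut $\cH_t$ into two tensor factors, flatten the second factor with a much smaller parameter $f'$, and use its first $f'$ coordinates as the seed for the first factor. Proposition \ref{pro:cut} shows that a suitable cut is always found among polynomially many candidates.

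\subsection{Three Ingredients}
The first ingredient reduces flattening to a lower bound for isometries. Its proof is in Appendix \ref{app:dual}.

\begin{lm}\label{lm:dual}
Suppose that a family on $\cH_t$ satisfies $\E_U\|UB\|_{(f)}^\circ\ge s/\nu$ for every isometry $B$ with $1\le s\le3^t9^{-f}$ columns. Then it is $(f,8\nu^3)$-flattening.
\end{lm}

The second ingredient provides the cut. Its proof is in Appendix \ref{app:cut}.

\begin{pro}\label{pro:cut}
Let $0\le f'<f\le t/2$ be integers, and put
\[
h=f-f',\qquad M=5f,\qquad c_0=\min\{t,500f^2\},\qquad\eta=10^{-5}f^{-4}.
\]
There are explicit unitaries $G_1,\dots,G_M$ on $\cH_t$ with the following property. For every isometry $B$ with $1\le s\le3^t9^{-f}$ columns, there exist an index $i$, an integer $0\le c<c_0$, an isometry $J:\CC^N\to\cH_{t-c}$ with $1\le N\le3^{t-c}9^{-f'}$, and a matrix $R:\CC^s\to\cH_c\otimes\CC^N$ such that
\begin{equation}\label{cut}
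\|R\|\le1,\qquad\|\cE_c(RR^*)\|\le27\cdot9^{-h},\qquad\re\langle G_iB,(I\otimes J)R\rangle\ge\eta s .
\end{equation}
\end{pro}

The third ingredient flattens such a matrix $R$ while acting only on $\cH_c$. Its proof is in Appendix \ref{app:decouple}.

\begin{pro}\label{pro:decouple}
Let $1\le g\le c$ be integers and let $\delta\in(0,1)$. There are an integer $d\le C\log^3(2c/\delta)$ and unitaries $V_\theta$ on $\cH_c$, indexed by $\theta\in\FF_3^d$ and each computable in time polynomial in $3^c/\delta$, with the following property. For all $N$ and $s$ and every $R:\CC^s\to\cH_c\otimes\CC^N$ satisfying
\[
\|R\|\le1,\qquad\|\cE_c(RR^*)\|\le9^{-g-4}\delta,
\]
there are matrices $Y_\theta$ such that
\begin{equation}\label{decouple}
\|Y_\theta\|_{(g)}\le1,\qquad\E_\theta\|(V_\theta\otimes I)R-Y_\theta\|_\rmF^2\le6g\sqrt\delta\,s .
\end{equation}
\end{pro}

For $g=0$ we set $d=0$ and $V_\theta=I$. Then \eqref{decouple} holds with $Y_\theta=R$ whenever $\|R\|\le1$.

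\subsection{The Recursion}
\begin{IEEEproof}[Proof of Theorem \ref{thm:flat}]
We construct $(f,L(f))$-flattening families by induction on $f$, simultaneously for all $t\ge2f$. For $f=0$ take the identity alone and $L(0)=1$.

\emph{1) Parameters.} For $f\ge1$, let $f'=\lceil f^{1/20}\rceil-1<f$ and $L'=L(f')$. Let $h,M,c_0,\eta$ be as in Proposition \ref{pro:cut}. Let $k$ be the smallest integer with $3^k\ge24fL'^2/\eta^2$, and put
\[
\delta=9^{-k},\qquad g=\max\{h-k-6,0\}.
\]
Then $6g\sqrt\delta\le\eta^2/(4L'^2)$. If $g\ge1$, we also have $27\cdot9^{-h}\le9^{-g-4}\delta$.

\emph{2) The family.} Choose $(i,c)$ uniformly subject to
\begin{equation}\label{range}
1\le i\le M,\qquad g\le c\le\min\{c_0-1,\ t-2f'\}.
\end{equation}
Step 3 shows that this range is not empty. Given $c$, let $U'$ be a member of the $(f',L')$-flattening family on $\cH_{t-c}$. Let $V_\theta$, $\theta\in\FF_3^d$, be the unitaries of Proposition \ref{pro:decouple} for $g,c,\delta$. Choose an independent uniform string $\xi$ of $\max\{d-f',0\}$ symbols of $\FF_3$. For $x\in\FF_3^{f'}$, let $\theta(x,\xi)$ consist of the first $d$ symbols of the concatenation $(x,\xi)$. On $\cH_c\otimes\cH_{f'}\otimes\cH_{t-c-f'}$ define the unitary
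\[
\widetilde V_\xi=\sum_{x\in\FF_3^{f'}}V_{\theta(x,\xi)}\otimes\e_x\e_x^*\otimes I .
\]
Let $\Pi$ be a permutation of the tensor factors that moves the factors $1,\dots,g$ and $c+1,\dots,c+f'$ to the first $g+f'$ positions. The family consists of the unitaries
\[
U=\Pi\,\widetilde V_\xi\,(I\otimes U')\,G_i .
\]

\emph{3) The flattening property.} Let $B$ be an isometry with $1\le s\le3^t9^{-f}$ columns, and take $i,c,J,R$ from Proposition \ref{pro:cut}. Since $N\ge1$, we have $c\le t-2f'$. By \eqref{cut}, \eqref{foldnorm}, and \eqref{foldcompare},
\[
\eta^2\le\|R\|^2\le9^c\|\cE_c(RR^*)\|\le27\cdot9^{c-h}.
\]
Hence $9^{h-c}\le27/\eta^2\le9^{k+6}$, so $c\ge g$. Thus $(i,c)$ satisfies \eqref{range}. It is chosen with probability at least $1/(2500f^3)$, and we condition on this choice.

By induction, $J=\E_{U'}U'^*J_{U'}$ with $\|J_{U'}\|_{(f')}\le L'$. In terms of the row blocks $J_{U',x}$, $x\in\FF_3^{f'}$, this bound reads
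\begin{equation}\label{blocks}
\sum_xJ_{U',x}J_{U',x}^*\preceq3^{-f'}L'^2I .
\end{equation}
Let $Y_\theta$ be the matrices in \eqref{decouple} for $R$. Define two matrices, depending on $U'$ and $\xi$, by
\begin{align*}
Z&=\widetilde V_\xi(I\otimes J_{U'})R=\sum_x(I\otimes\e_x\otimes J_{U',x})\,(V_{\theta(x,\xi)}\otimes I)R,\\
Y&=\sum_x(I\otimes\e_x\otimes J_{U',x})\,Y_{\theta(x,\xi)} .
\end{align*}
We need three estimates. First, \eqref{cut} gives
\begin{equation}\label{est1}
\E\,\re\langle UB,\Pi Z\rangle=\E\,\re\langle G_iB,(I\otimes U'^*J_{U'})R\rangle\ge\eta s .
\end{equation}
Second, terms with different $x$ are orthogonal, and $\|J_{U',x}\|^2\le3^{-f'}L'^2$ by \eqref{blocks}. The seed $\theta(x,\xi)$ is uniform when $x$ and $\xi$ are uniform. Therefore
\begin{equation}\label{est2}
\E\|Z-Y\|_\rmF^2\le L'^2\,\E_\theta\|(V_\theta\otimes I)R-Y_\theta\|_\rmF^2\le\eta^2s/4 .
\end{equation}
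Third, tracing out the factor that carries $\e_x$ removes all cross terms, so
\[
\tr_{g+f'}(\Pi YY^*\Pi^*)=\sum_x(I\otimes J_{U',x})\,\tr_g\big(Y_{\theta(x,\xi)}Y_{\theta(x,\xi)}^*\big)\,(I\otimes J_{U',x})^*
\preceq3^{-g-f'}L'^2I .
\]
Here we used $\tr_g(Y_\theta Y_\theta^*)\preceq3^{-g}I$ and \eqref{blocks}. Thus $\|\Pi Y\|_{(g+f')}\le L'$. Since $0\le f-g-f'\le k+6$, \eqref{foldcompare} gives
\begin{equation}\label{est3}
\|\Pi Y\|_{(f)}\le3^{k+6}L' .
\end{equation}

As $\|UB\|_\rmF=\sqrt s$, \eqref{est1} and \eqref{est2} imply $\E\,\re\langle UB,\Pi Y\rangle\ge\eta s/2$. We divide by the bound \eqref{est3} and remove the conditioning on $(i,c)$ to obtain
\[
\E_U\|UB\|_{(f)}^\circ\ge s/\nu,\qquad\nu=5000f^3\,3^{k+6}L'/\eta .
\]
By Lemma \ref{lm:dual}, the family is flattening with $L(f)=8\nu^3$.

\emph{4) Growth of the parameters.} Since $3^k\le72fL'^2/\eta^2$, we have
\begin{equation}\label{recursion}
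L(f)\le Cf^{48}L(f')^9 .
\end{equation}
For $f\ge2^{100}$ we have $(f'+1)^9\le f^{1/2}$. Choose $C_1$ so large that $L(f)\le(f+1)^{C_1}$ for the finitely many smaller $f$, and that the factor $Cf^{48}$ in \eqref{recursion} is at most $f^{C_1/2}$ for $f\ge2^{100}$. Induction then gives $L(f)\le(f+1)^{C_1}$ for all $f$.

This bound was obtained without reference to the seed length. It implies $1/\delta\le(f+1)^C$. Since $c\le500f^2$, it follows that $d\le C\log^3(f+1)$. On the other hand $f'\ge f^{1/20}-1$, so the length of $\xi$ is bounded by an absolute constant. If $D(f)$ is the largest size of the family over all $t$, then $D(f)\le Cf^3D(f')$. The same induction gives $D(f)\le(f+1)^C$.

Finally, the recursion has depth at most $f$ and at most $D(f)$ leaves. Each step multiplies matrices of order at most $n=3^t$ and uses at most $Cn$ of the matrices $V_\theta$. The total time is polynomial in $n$.
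\end{IEEEproof}

\section{Conclusions}\label{sec:concl}
We constructed, in deterministic polynomial time, measurement operators whose size and $\ell_*$-CMSV are optimal up to polylogarithmic factors at every rank. For these operators, the stability of the mBP, the mDS, and the mLASSO holds with certainty, and the $\ell_*$-CMSV need not be computed. For exact recovery the overhead depends only on the ratio $n_2/r$.

The constants and the exponents of the logarithms are large, and we have not optimized them, so the result is asymptotic in nature. It remains open whether an explicit normalized operator can have $m=O(rn_2)$ together with $\rho_r(\A)$ bounded below by a constant. Our argument gives only the lower bound on $\|\A(X)\|_2$ that recovery requires. It does not provide explicit two-sided restricted isometries, nor a way to certify a given random operator.

\appendices

\section{Proof of Lemma \ref{lm:dual}}\label{app:dual}
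Put $F=3^f$. For a matrix $Z$ and $x>0$, let $N_U(Z,x)$ be the number of singular values of $\cF_f(UZ)$ that are at least $x/(2\nu\sqrt F)$.

Let $B$ be an isometry as in the hypothesis. The matrix $\cF_f(UB)$ has at most $Fs$ singular values, and their squares sum to $s$. Separating the small singular values from the others gives
\[
\frac{\sqrt Fs}{\nu}\le\E_U\|\cF_f(UB)\|_*\le\frac{\sqrt Fs}{2\nu}+\sqrt{s\,\E_UN_U(B,1)} .
\]
Hence $\E_UN_U(B,1)\ge Fs/(4\nu^2)$.

Now let $Z$ be any matrix with at most $3^t9^{-f}$ columns, and let $s(x)$ be the number of its singular values that are at least $x$. If $s(x)\ge1$, the singular value decomposition gives a matrix $S$ with $\|S\|\le1/x$ such that $ZS$ is an isometry with $s(x)$ columns. Since $\cF_f(UZS)=\cF_f(UZ)(I\otimes S)$, we have $N_U(Z,x)\ge N_U(ZS,1)$. Therefore $\E_UN_U(Z,x)\ge Fs(x)/(4\nu^2)$ for all $x>0$. Integration over $x$ yields
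\[
2\nu\sqrt F\;\E_U\|\cF_f(UZ)\|_*\ge\frac F{4\nu^2}\|Z\|_*,
\qquad\text{that is,}\qquad
\E_U\|UZ\|_{(f)}^\circ\ge\frac{\|Z\|_*}{8\nu^3}.
\]
The left side of the last inequality is the support function of the compact convex set $\{\E_UU^*B_U:\|B_U\|_{(f)}\le1\}$. The right side is the support function of the operator norm ball of radius $1/(8\nu^3)$. The first set therefore contains the second, which proves the lemma.

\section{Proof of Proposition \ref{pro:cut}}\label{app:cut}
Put
\[
\alpha=s3^{-t}\le9^{-f},\qquad\gamma=3\cdot9^{-h}\le\tfrac13,\qquad\beta=\alpha/\gamma\le\tfrac13\,9^{-f'} .
\]
Let $\ntr$ denote the trace divided by the dimension. Once the $G_i$ are defined, let $Q_{i,c}$ be the spectral projection of $\cE_c(G_iBB^*G_i^*)$ for the interval $(\gamma,\infty)$. It acts as the identity on the first $c$ factors, and Markov's inequality gives $\ntr Q_{i,c}\le\beta$.

\emph{1) Choice of $i$.} We construct the $G_i$, independently of $B$, so that for some $i$
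\begin{equation}\label{escape}
\|(I-Q_{i,c_0})G_iB\|_\rmF\ge\frac{\sqrt s}{2M}.
\end{equation}
If $c_0=t$, take $G_i=I$. Then $\cE_t(BB^*)=\alpha I$ and $\alpha<\gamma$, so $Q_{i,c_0}=0$ and \eqref{escape} holds.

Otherwise $c_0=500f^2$. Divide the first $c_0$ factors into $M$ groups of $100f$ factors, and index their basis vectors by $a=(a_1,\dots,a_M)$ with $a_i\in\FF_3^{100f}$. Apply Lemma \ref{lm:expander} on $\cH_{t-c_0}$ with $k=50f$. The contraction factor is
\[
\lambda=0.9^{50f}\le162^{-f}\le9^{-f}/18 .
\]
Define $G_i=\sum_a\e_a\e_a^*\otimes O_{a_i}$. Write $Q_{i,c_0}=I\otimes Q_i'$, and put
\[
P_i=G_i^*Q_{i,c_0}G_i=\sum_a\e_a\e_a^*\otimes O_{a_i}^*Q_i'O_{a_i}.
\]
Suppose that \eqref{escape} fails for every $i$. The identity $I-P_1\cdots P_M=\sum_iP_1\cdots P_{i-1}(I-P_i)$ then gives $\|P_1\cdots P_MB\|_\rmF>\sqrt s/2$. With $x_j=3^{-t}\|P_1\cdots P_j\|_\rmF^2$, we conclude that $x_M>\alpha/4$.

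To bound $x_M$ from above, let $Z_j=(O_{a_1}^*Q_1'O_{a_1})\cdots(O_{a_j}^*Q_j'O_{a_j})$. Then $x_j=\E_a\ntr(Z_j^*Z_j)$. Since $Z_j$ is a contraction, $\ntr((Z_j^*Z_j)^2)\le\ntr(Z_j^*Z_j)\le\ntr Q_1'\le\beta$. Averaging over $a_{j+1}$ and using Lemma \ref{lm:expander} and the Cauchy--Schwarz inequality, we find
\[
x_{j+1}=\E_a\,\ntr\big(Z_j^*Z_j\,O_{a_{j+1}}^*Q'_{j+1}O_{a_{j+1}}\big)\le\beta x_j+\lambda\beta .
\]
As $x_1\le\beta\le1/3$, it follows that $x_M\le\beta(\beta^{M-1}+2\lambda)$. Both $\beta^{M-1}$ and $2\lambda$ are at most $9^{-f}/9\le\gamma/27$. Hence $x_M\le2\alpha/27$. This contradiction proves \eqref{escape}.

\emph{2) Choice of $c$.} Fix an index $i$ satisfying \eqref{escape}, and write $\tilde B=G_iB$ and $Q_c=Q_{i,c}$. Since $\gamma<1$, we have $\|Q_0\tilde B\|_\rmF^2=s$. By \eqref{escape}, $\|Q_{c_0}\tilde B\|_\rmF^2\le s-s/(4M^2)$. Hence some $c<c_0$ satisfies
\[
\|Q_c\tilde B\|_\rmF^2-\|Q_{c+1}\tilde B\|_\rmF^2\ge\frac s{4M^2c_0}\ge2\eta s .
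\]
Put $B'=Q_c(I-Q_{c+1})\tilde B$, which is a contraction. Then
\[
\re\langle\tilde B,B'\rangle=\|Q_c\tilde B\|_\rmF^2-\re\langle Q_c\tilde B,Q_{c+1}\tilde B\rangle
\ge\tfrac12\big(\|Q_c\tilde B\|_\rmF^2-\|Q_{c+1}\tilde B\|_\rmF^2\big)\ge\eta s .
\]

The matrix $\cE_{c+1}(\tilde B\tilde B^*)$ is the average of the conjugates of $\cE_c(\tilde B\tilde B^*)$ by the nine Weyl matrices of the factor $c+1$. One of them is the identity, so $\cE_c(\tilde B\tilde B^*)\preceq9\cE_{c+1}(\tilde B\tilde B^*)$. Both $Q_c$ and $Q_{c+1}$ act as the identity on the first $c$ factors. Consequently,
\[
\cE_c(B'B'^*)=Q_c(I-Q_{c+1})\,\cE_c(\tilde B\tilde B^*)\,(I-Q_{c+1})Q_c\preceq9\gamma I=27\cdot9^{-h}I .
\]

Write $Q_c=I\otimes JJ^*$, where $J$ is an isometry with $N$ columns. Then $N\le3^{t-c}\beta\le3^{t-c}9^{-f'}$, and $N\ge1$ because $B'\ne0$. The matrix $R=(I\otimes J^*)B'$ satisfies $(I\otimes J)R=B'$, and all three conditions in \eqref{cut} follow.

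\section{Proof of Proposition \ref{pro:decouple}}\label{app:decouple}
Let $R_x$, $x\in\FF_3^c$, be the row blocks of $R$. Define a positive semidefinite operator on $\cH_c\otimes\CC^s$ by
\[
\Omega=\big(\cF_c(R)^*\cF_c(R)\big)^{\mathsf T}=\sum_{x,x'}\e_x\e_{x'}^*\otimes R_x^{\mathsf T}\overline{R_{x'}} .
\]
Replacing $R$ by $(V\otimes I)R$ conjugates $\Omega$ by $V\otimes I$. The hypotheses give
\begin{equation}\label{omega}
\tr\Omega\le s,\qquad\tr_c\Omega=(R^*R)^{\mathsf T}\preceq I,\qquad\|\Omega\|=3^c\|\cE_c(RR^*)\|\le3^{c-2g-8}\delta .
\end{equation}
We shall construct from the seed $\theta$, independently of $R$, a subspace $\Gamma_\theta\subset\FF_3^{2c}$ of dimension $2g$ on which $[\cdot,\cdot]$ is nondegenerate and for which
\begin{equation}\label{goal}
\E_\theta\|\cP_{\Gamma_\theta}(\Omega)-\cP_{\{0\}}(\Omega)\|_*\le6g\sqrt\delta\,s .
\end{equation}

\emph{1) Adding one direction.} We claim that if $T$ is a fixed subspace with $\dim T\le2g+8$ and $u$ is $\delta$-biased, then
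\begin{equation}\label{onestep}
\E_u\|\cP_{u+T}(\Omega)\|_*\le\sqrt{2\delta}\,s .
\end{equation}
Put $\Omega_v=W_v\Omega W_v^*$ and $\Sigma=\E_{v\in T^\perp}\Omega_v$. For $v\in T^\perp$, the matrix $\Sigma$ commutes with $W_v$ and its range contains the range of $\Omega_v$. Negative powers of $\Sigma$ are taken on its range. Define
\[
\psi(v)=\tr\big(\Omega\Sigma^{-1/2}\Omega_v\Sigma^{-1/2}\big)\ge0,\qquad v\in T^\perp .
\]
H\"older's inequality with exponents $4,2,4$, followed by \eqref{twirl}, gives
\begin{equation}\label{holder}
\|\cP_{u+T}(\Omega)\|_*^2\le(\tr\Sigma)\,\|\Sigma^{-1/4}\cP_{u+T}(\Omega)\Sigma^{-1/4}\|_\rmF^2
=(\tr\Omega)\;\E_{v\in T^\perp}\,\omega^{-[v,u]}\psi(v).
\end{equation}
We have $\E_{v\in T^\perp}\psi(v)=\tr\Omega\le s$. Moreover, $\tr(\Sigma^{-1}\Omega_v)$ does not depend on $v\in T^\perp$, so it equals its average, which is the rank of $\Sigma$. Thus
\[
\psi(0)\le\|\Omega\|\tr(\Sigma^{-1}\Omega)\le\|\Omega\|\,3^cs .
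\]
Average \eqref{holder} over $u$. The point $v=0$ has weight $3^{\dim T-2c}$, and every other character has average of modulus at most $\delta$. By \eqref{omega},
\[
\E_u\|\cP_{u+T}(\Omega)\|_*^2\le s^2\big(\delta+\|\Omega\|3^{\dim T-c}\big)\le2\delta s^2,
\]
which proves \eqref{onestep}.

\emph{2) A weak design.} Let $z:\FF_3^b\to\FF_3^{2c}$ be the map of Lemma \ref{lm:bias}. Following \cite{RRV}, choose functions $\phi_1,\dots,\phi_{2g}$ from $\{1,\dots,b\}$ to itself whose graphs $S_i$ satisfy
\begin{equation}\label{design}
\sum_{j<i}3^{|S_i\cap S_j|}\le8(i-1).
\end{equation}
For a uniformly random $\phi_i$, each summand has expectation $(1+2/b)^b<8$. Fixing the values of $\phi_i$ one at a time, without increasing the conditional expectation of the sum, therefore achieves \eqref{design} in deterministic polynomial time.

\emph{3) Construction of $\Gamma_\theta$.} We proceed in stages, starting from $\Gamma=\{0\}$. Suppose that the earlier stages have produced a nondegenerate subspace $\Gamma$ of dimension $2g_0<2g$. Put $\ell=\lceil(g-g_0)/9\rceil$. Since $g_0+\ell\le c$, we can choose a nondegenerate subspace $\Gamma'\subset\Gamma^\perp$ of dimension $2\ell$ that depends only on $\Gamma$.

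Read a new segment $\zeta\in\FF_3^{b\times b}$ of the seed, and put
\[
z_i=z(\zeta_{1,\phi_i(1)},\dots,\zeta_{b,\phi_i(b)}),\qquad1\le i\le2\ell .
\]
Let $z_i'$ be the component of $z_i$ in the last summand of the orthogonal decomposition $\FF_3^{2c}=\Gamma\oplus\Gamma'\oplus(\Gamma+\Gamma')^\perp$. Let $(\Delta_{ij})$ be the standard invertible alternating matrix of order $2\ell$. Every alternating matrix of order $2\ell$ is congruent to the direct sum of a standard block and a zero block. It is therefore the Gram matrix of some $2\ell$ vectors of $\Gamma'$, possibly dependent. Thus Gaussian elimination finds $v_1,\dots,v_{2\ell}\in\Gamma'$ with
\[
[v_i,v_j]=\Delta_{ij}-[z_i',z_j'] .
\]
The vectors $u_i=v_i+z_i'$ lie in $\Gamma^\perp$, have Gram matrix $(\Delta_{ij})$, and satisfy
\begin{equation}\label{congruent}
u_i\in z_i+\Gamma+\Gamma' .
\end{equation}
Adjoining them to $\Gamma$ gives a nondegenerate subspace of dimension $2(g_0+\ell)$. After $O(\log(2g))$ stages the dimension is $2g$, and the result is $\Gamma_\theta$. The total seed length is $d=O(b^2\log(2g))\le C\log^3(2c/\delta)$.

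\emph{4) Proof of \eqref{goal}.} Consider the step at which $u_i$ is adjoined to $T_0=\Gamma+\operatorname{span}\{u_1,\dots,u_{i-1}\}$. The projection of $\Omega$ changes by
\[
\cP_{u_i+T_0}(\Omega)+\cP_{-u_i+T_0}(\Omega),
\]
and these two terms are adjoints of each other. Condition on the earlier segments of the seed and on the entries of $\zeta$ outside $S_i$. Then $z_i$ is $\delta$-biased, while $z_j$ takes at most $3^{|S_i\cap S_j|}$ values. Let $T$ be spanned by $\Gamma$, $\Gamma'$, and all possible values of the $z_j$ with $j<i$. This subspace is fixed under the conditioning. By \eqref{design} and $9\ell\le g-g_0+8$,
\[
\dim T\le2g_0+2\ell+8(2\ell-1)\le2g+8 .
\]
By \eqref{congruent}, we always have $u_i+T_0\subset z_i+T$. Hence $\cP_{u_i+T_0}=\cP_{u_i+T_0}\cP_{z_i+T}$, and
\[
\|\cP_{u_i+T_0}(\Omega)\|_*\le\|\cP_{z_i+T}(\Omega)\|_* .
\]
By \eqref{onestep}, the change at this step has expected nuclear norm at most $2\sqrt{2\delta}\,s$. There are $2g$ steps and $4\sqrt2<6$, so \eqref{goal} follows.

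\emph{5) The matrices $V_\theta$ and $Y_\theta$.} Extend a symplectic basis $(p_j,p_j')_{j\le g}$ of $\Gamma_\theta$ to a symplectic basis $(p_j,p_j')_{j\le c}$ of $\FF_3^{2c}$, with $[p_j',p_j]=1$. The projection $\prod_j\frac13(I+W_{p_j'}+W_{p_j'}^2)$ has trace one. Let $\boldsymbol\varphi$ be a unit vector in its range. The vectors $W_{p_1}^{x_1}\cdots W_{p_c}^{x_c}\boldsymbol\varphi$, $x\in\FF_3^c$, are joint eigenvectors of the $W_{p_j'}$ with distinct tuples of eigenvalues, so they form an orthonormal basis. Let $V_\theta$ map them to the vectors $\e_x$. Conjugation by $V_\theta$ carries $W_{p_j}$ and $W_{p_j'}$ to the shift and the modulation of the $j$th factor. It therefore carries $\operatorname{span}\{W_u:u\in\Gamma_\theta\}$ onto the algebra of all operators on the first $g$ factors. These computations take time polynomial in $3^c/\delta$.

Put $Z_\theta=\cF_g((V_\theta\otimes I)R)$. Tracing the factors $g+1,\dots,c$ out of $(V_\theta\otimes I)\Omega(V_\theta\otimes I)^*$ gives $(Z_\theta^*Z_\theta)^{\mathsf T}$. Thus, after conjugation by $V_\theta\otimes I$, the matrix $\cP_{\Gamma_\theta}(\Omega)$ becomes the tensor product of $(Z_\theta^*Z_\theta)^{\mathsf T}$ with $3^{g-c}I$ on those factors. The matrix $\cP_{\{0\}}(\Omega)=3^{-c}I\otimes(R^*R)^{\mathsf T}$ is unchanged. Hence
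\[
\|Z_\theta^*Z_\theta-3^{-g}I\otimes R^*R\|_*=\|\cP_{\Gamma_\theta}(\Omega)-\cP_{\{0\}}(\Omega)\|_* .
\]
Define $Y_\theta$ by letting $\cF_g(Y_\theta)$ be the matrix $Z_\theta$ with its singular values truncated at $3^{-g/2}$. Then $\|Y_\theta\|_{(g)}\le1$. Since $R^*R\preceq I$,
\begin{align*}
\|(V_\theta\otimes I)R-Y_\theta\|_\rmF^2&=\sum_i\big(\sigma_i(Z_\theta)-3^{-g/2}\big)_+^2
\le\tr\big(Z_\theta^*Z_\theta-3^{-g}I\big)_+\\
&\le\|Z_\theta^*Z_\theta-3^{-g}I\otimes R^*R\|_*,
\end{align*}
where $(\cdot)_+$ denotes the positive part. Averaging over $\theta$ and using \eqref{goal} proves \eqref{decouple}.

\end{document}
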